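# Optimal convex planar domains for Dirichlet eigenvalues are piecewise analytic and $C^{1,1/2}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a convex planar domain minimizing the $k$-th Dirichlet eigenvalue at fixed area is bounded by finitely many segments and analytic arcs, and is of class $C^{1,1/2}$. The exponent is sharp for $k=2$. This settles, in the plane and for every $k$, the regularity problem stated by Lamboley and Prunier.

## 1. Introduction

Let $\lambda_1(\Omega)\le\lambda_2(\Omega)\le\cdots$ be the eigenvalues of the Dirichlet Laplacian. The problem
$$\min\{\lambda_k(\Omega):\ \Omega\subset\mathbb R^2\text{ open and convex},\ |\Omega|=1\}\tag{$P_k$}$$
has a solution for every $k$ [He]. To my knowledge, the best previous results on its regularity are the following.

* Bucur [Bu] proved that minimizers are $C^1$.
* Henrot and Oudet [HO] showed that the stadium does not solve $(P_2)$. They also stated that the optimal boundary has exactly two segments, but Lamboley [La] pointed out a gap in the proof of the upper bound.
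* Lamboley [La] proved that a solution of $(P_2)$ is $C^{1,1/2}$ and no better, **assuming** that its boundary has finitely many segments. He observed that it was not even known whether the boundary contains a strictly convex arc.

Lamboley and Prunier [LP, §1] state the sharp regularity for general $k$, in any dimension, as an open problem, with $C^{1,1/2}$ as the expected answer. The $C^{1,1}$ theorems of [LNP, LP] need a perimeter term and do not apply to $(P_k)$.

A *side* of a convex domain is a maximal nondegenerate closed segment in its boundary.

**Theorem 1.** *Let $F\in C^1((0,\infty)^k)$. Let $\Omega\subset\mathbb R^2$ be a local minimizer, for the Hausdorff distance, of $F(\lambda_1,\dots,\lambda_k)$ among bounded convex domains of the same area. Assume that*
$$\Lambda:=\frac1{|\Omega|}\sum_{j=1}^k\lambda_j(\Omega)F_j>0,\qquad F_j:=\partial_jF(\lambda_1(\Omega),\dots,\lambda_k(\Omega)).$$
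*Then:*

1. *$\Omega$ has finitely many sides (possibly none), and they are pairwise disjoint.*
2. *$\partial\Omega$ is real analytic except at the endpoints of the sides.*
3. *Near such an endpoint, after an isometry, $\partial\Omega$ is the graph*
$$y=0\quad(x\le0),\qquad y=x^m h(x)\quad(x\ge0),$$
*where $h$ is real analytic near $0$, $h(0)>0$, and $m\in\{\frac32,\frac72,\frac{11}2,\dots\}$.*

*In particular, every solution of $(P_k)$ is of class $C^{1,1/2}$.*

The eigenvalues may be multiple, and $F$ need not be monotone.

**Theorem 2.** *If $\Omega$ solves $(P_2)$, then $m=\frac32$ at an endpoint of some side. Hence $\partial\Omega$ is not $C^{1,\alpha}$ for any $\alpha>\frac12$.*

Theorem 1 is the main result, and it is new already for $(P_2)$. Sharpness for $k=2$ also follows by combining Theorem 1 with [La], where an unconditional proof of sharpness was announced. We include a direct proof. We do not treat dimensions three and higher, and we do not determine the number of sides.

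**Method.** We start from Plakhov's approach to Newton's problem [Pl]: cut off a thin cap, normalize the measure it carries, pass to the limit, and constrain the limit by an exact integral identity. (For other uses of cutting, see [Bu, LP].) Here the measure is weighted by a combination $Q$ of squared normal derivatives of eigenfunctions, and the identity is Rellich's. The cuts show that $Q$ has a local minimum inside every side, however short (§2).

The main new step shows that such minima cannot accumulate at an extreme point (§§3–4). We test against a rational function with double poles at $n$ of the minima. This bounds the total curvature of a fixed arc around the accumulation point by $Cn(2/3)^{2n}$.

We also use conformal coordinates as in [La], an integral operator of Vekua's type [Ve], and Lewy's method of analytic continuation [Le].

## 2. Cutting caps

We identify $\mathbb R^2$ with $\mathbb C$, and $\Omega$ is always as in Theorem 1. Let $E$ be the set of extreme points of $\overline\Omega$. It is the complement in $\partial\Omega$ of the relative interiors of the sides. In this section $0\in\Omega$, $\nu$ is the outer normal, and $d\sigma=(z\cdot\nu)\,ds$.

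An eigenfunction $u$ of a convex domain, with eigenvalue $\lambda$, belongs to $H^2(\Omega)$ [Gr]. Half-plane barriers and interior estimates give the standard bound
$$\sup_{\Omega\cap B_r(p)}|\nabla u|\le C(r^{-1}+\lambda r)\sup_{\Omega\cap B_{2r}(p)}|u|,\qquad p\in\partial\Omega.\tag{1}$$
In particular, $\nabla u$ is bounded.

**Lemma 3.** *There are real eigenfunctions $u_1,\dots,u_N$ and real numbers $c_i$ such that $Q=\sum_i c_i(\partial_\nu u_i)^2$ satisfies*
$$\int_{\partial\Omega}(Q-1)\,d\sigma=0,\tag{2}$$
$$\int_{\partial\Omega}(Q-1)(\ell-1)_+\,d\sigma\ge0\quad\text{for every linear }\ell:\mathbb R^2\to\mathbb R.\tag{3}$$
*If $F=\lambda_2$, one can take $Q=(\partial_\nu u)^2$ with $u$ a second eigenfunction.*

*Proof.* Let $\rho$ be the gauge of $\Omega$, and let $\psi:\mathbb R^2\to\mathbb R$ be convex and positively $1$-homogeneous. For small $t>0$, the set $\Omega_t=\{\rho+t\psi<1\}$ is convex. It is the image of $\Omega$ under $z\mapsto z/(1+t\psi/\rho)$. This map equals $\mathrm{id}+tV+O(t^2)$ in $W^{1,\infty}$, with $V=-z\psi/\rho$. The derivative of $|\Omega_t|$ at $0$ is $-\int\psi\,d\sigma$.

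Pull the Rayleigh quotient back to $\Omega$. By first-order perturbation theory (see [HP, §5.7]), the right derivatives of the eigenvalues issuing from $\lambda$ are, in increasing order, the eigenvalues of the following quadratic form on the $\lambda$-eigenspace:
$$\int_\Omega\big[(|\nabla u|^2-\lambda u^2)\operatorname{div}V-2\nabla u\cdot DV\nabla u\big]=\int_{\partial\Omega}(\partial_\nu u)^2\psi\,d\sigma .$$
The integration by parts is valid because $u\in H^2$.

Let $\mathcal Q$ be the convex hull of the functions $\Lambda^{-1}\sum_jF_j(\partial_\nu e_j)^2$, where $e_j$ is any $L^2$-normalized eigenfunction for $\lambda_j$. It is a compact convex subset of a finite-dimensional space.

After rescaling to area $|\Omega|$, the domain $\Omega_t$ has eigenvalues $\lambda_j(\Omega_t)|\Omega_t|/|\Omega|$. Minimality therefore gives
$$\max_{Q\in\mathcal Q}\int(Q-1)\psi\,d\sigma\ge0\quad\text{for every }\psi .$$
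The functions $\psi$ form a convex set. By the minimax theorem, one $Q\in\mathcal Q$ works for all $\psi$.

Rellich's identity $\int(\partial_\nu e_j)^2d\sigma=2\lambda_j$ and the identity $\int d\sigma=2|\Omega|$ give (2). Taking $\psi=\max(\rho,\ell)$, the gauge of $\Omega$ with the cap $\{\ell\ge1\}$ cut off, gives (3).

If $F=\lambda_2$, then since $\lambda_1<\lambda_2$, the right derivative of $\lambda_2$ is the *least* eigenvalue of the form. So $Q=\Lambda^{-1}(\partial_\nu e_2)^2$ works for any $e_2$. ∎

Let $f:\mathbb D\to\Omega$ be a conformal map from the unit disc, extended to a homeomorphism of the closures.

**Proposition 4.**

(a) *$\partial\Omega$ is $C^1$, and $u_i\circ f\in C^1(\overline{\mathbb D})$.*

(b) *$|f'|$ is bounded above and below by positive constants. The continuous function $B=\sum_i c_i(\partial_r(u_i\circ f))^2$ on $\partial\mathbb D$ is positive on $f^{-1}(E)$.*

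(c) *$Q=1$ almost everywhere on $E$.*

(d) *Parametrize a side by arclength $s\in[0,l]$, starting from either endpoint. Then*
$$\mu(s):=\int_0^s(s-\tau)(Q(\tau)-1)\,d\tau\ge0,$$
*and $Q$ has a local minimum in $(0,l)$.*

*Proof.* An extreme point lies in arbitrarily small caps $\overline\Omega\cap\{\ell>1\}$. By (3),
$$\{Q\ge1\}\text{ has positive length in every neighbourhood of every point of }E.\tag{4}$$

(a) Suppose that $p$ is a corner. After a rotation, $\Omega\subset\{|\arg(z-p)|<\alpha\}$ with $\alpha<\pi/2$. Choose $\gamma\in(1,2)$ with $\gamma\alpha<\pi/2$. The barrier
$$C\operatorname{Re}\big((z-p)^\gamma\big)-\tfrac14\|\Delta u_i\|_\infty|z-p|^2$$
gives $|u_i|\le C|z-p|^\gamma$. By (1), $Q\to0$ at $p$, contradicting (4). Hence $\partial\Omega$ is $C^1$.

Let $\vartheta(\zeta)$ be the angle of the tangent at $f(\zeta)$. The positive measure $d\vartheta$ has mass $2\pi$, has no atoms, and has support $f^{-1}(E)$. The Schwarz–Christoffel representation of convex maps (see [Po, Ch. 3]) gives $|f'|=G$ in $\mathbb D$, where
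$$G(w)=|f'(0)|\exp\Big(-\frac1\pi\int\log|w-\zeta|\,d\vartheta(\zeta)\Big).$$
On $\overline{\mathbb D}$, the function $G$ is lower semicontinuous and at least $|f'(0)|/4$. On $\partial\mathbb D$ it is the radial limit of $|f'|$.

Since $d\vartheta$ has no atoms, $|f'(w)|\le C_\varepsilon(1-|w|)^{-\varepsilon}$ for every $\varepsilon>0$. Thus $\Delta(u_i\circ f)\in L^q(\mathbb D)$ for all finite $q$, and $u_i\circ f\in C^1(\overline{\mathbb D})$.

(b) The boundary map of $f$ and its inverse preserve null sets [Po, Ch. 6], and $Q\circ f=B/G^2$ almost everywhere. By (4) and lower semicontinuity,
$$G^2\le B\quad\text{on }f^{-1}(E).\tag{5}$$
So $B>0$ there, and $G$ is bounded on the support of $d\vartheta$. The maximum principle for logarithmic potentials [Ra, Thm. 3.1.4] says that the same bound for $G$ holds everywhere.

(c) Let $\Gamma=\partial\Omega\cap\{\ell_0=1\}$ be a side, with $\ell_0$ linear. Every affine function on $\Gamma$ is the restriction of a linear function $\ell_1$. Apply (3) to $\ell_0+\varepsilon\ell_1$, divide by $\varepsilon$, and let $\varepsilon\downarrow0$. Since $z\cdot\nu$ is constant on $\Gamma$, dominated convergence gives
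$$\int_\Gamma(Q-1)(\ell_1)_+\,ds\ge0.\tag{6}$$
In particular $\int_\Gamma(Q-1)\,d\sigma\ge0$. By (5), also $Q\ge1$ almost everywhere on $E$. By (2), these nonnegative contributions sum to zero, so each vanishes.

(d) Inequality (6) gives $\mu\ge0$, and we have just shown that $\mu'(l)=0$. Consequently $\mu(l)=-\int_0^l\tau(Q-1)\,d\tau$, which is at most $0$ by (6). Thus $\mu$ and $\mu'$ vanish at both endpoints.

By odd reflection of the $u_i$, the function $Q$ is analytic on $(0,l)$. If $\mu\equiv0$, then $Q\equiv1$ and every point is a local minimum. Otherwise $\mu'$ takes a positive value and later a negative one. Then $\mu''=Q-1$ has signs $+,-,+$ at three successive points, so $Q$ has an interior local minimum. ∎

## 3. Holomorphic corrections of the gradient

For $a\in\partial\Omega$ with tangent angle $\theta_a$, put
$$S_a(z)=\bar a+e^{-2i\theta_a}(z-a).$$
Then $|\bar z-S_a(z)|$ is twice the distance from $z$ to the tangent line at $a$. Given an eigenfunction $u$ with eigenvalue $\lambda$, and $Z\in\mathbb C$, define
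$$v_{a,Z}(z)=\frac\lambda4\big(\bar z-S_a(z)\big)\,\beta\Big(\frac\lambda4(z-Z)\big(\bar z-S_a(Z)\big)\Big),\qquad \beta(t)=\sum_{n\ge0}\frac{(-t)^n}{n!\,(n+1)!}.$$

With $\xi=z-Z$ and $\eta=\bar z-S_a(Z)$, we have $\bar z-S_a(z)=\eta-e^{-2i\theta_a}\xi$. Termwise differentiation shows that $v=v_{a,Z}$ satisfies
$$v_{z\bar z}=-\tfrac\lambda4v,\qquad v_{\bar z}(Z)=\tfrac\lambda4.$$
Since also $u_{z\bar z}=-\frac\lambda4u$, the form $\omega_{a,Z}=v\,u_z\,dz+u\,v_{\bar z}\,d\bar z$ is closed in $\Omega$. Its coefficients are bounded, so its primitives extend continuously to $\overline\Omega$. Put
$$\mathcal X_a(Z)=2i\int_a^Z\omega_{a,Z},\qquad \mathcal W_a=2i\,u_z+\mathcal X_a .$$
The form depends holomorphically on $Z$, so $\partial_{\bar Z}\mathcal X_a=2i\frac\lambda4u$. Therefore **$\mathcal W_a$ is holomorphic in $\Omega$.**

We apply this to each component of $U=(u_1,\dots,u_N)$, with its own eigenvalue, and keep the same notation for the resulting vectors. On $\mathbb C^N$ we use the complex bilinear form $\langle\xi,\eta\rangle=\sum c_i\xi_i\eta_i$.

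### Local coordinates

Fix $p\in E$. After an isometry, $p=0$ and $\Omega$ lies in the upper half-plane. Composing $f$ with a Möbius map gives a conformal map $\varphi$ from the upper half-plane onto $\Omega$ with $\varphi(0)=0$. Write $D_r^+=\{|w|<r,\ \operatorname{Im}w>0\}$.

On $D_1^+$, the function $\log\varphi'$ is bounded. Since $\partial\Omega$ is $C^1$, its imaginary part is continuous up to the real axis [Po, Ch. 3]. There it equals the tangent angle $\theta(t)$ at $\varphi(t)$. The function $\theta$ is nondecreasing, and $\theta(0)=0$. Boundary values of bounded holomorphic functions are understood almost everywhere.

By Proposition 4, the vector $b=2i\,\partial_w(U\circ\varphi)$ is continuous on $\overline{D_1^+}$ and real on the real axis, and
$$\langle b(0),b(0)\rangle>0,\qquad Q\circ\varphi=\frac{\langle b,b\rangle}{|\varphi'|^2}\quad\text{a.e. on }(-1,1).\tag{7}$$

For real $t$, put $X_t=\mathcal X_{\varphi(t)}\circ\varphi$. Then $b+\varphi'X_t=\varphi'\cdot(\mathcal W_{\varphi(t)}\circ\varphi)$ is holomorphic, and $|X_t(w)|\le C|w-t|$. Hence, for small $\delta_0$ and $|t|<\delta_0$, the formula
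$$L_t=\tfrac12\log\langle b+\varphi'X_t,\ b+\varphi'X_t\rangle-\log\varphi'$$
defines a bounded holomorphic function on $D_{\delta_0}^+$. The first logarithm is the principal branch, evaluated in a small disc around $\langle b(0),b(0)\rangle$.

**Lemma 5.** *There is $K$ such that, for $|t|<\delta_0$,*
$$|\operatorname{Im}L_t(s)+\theta(s)|\le K|s-t|\,|\theta(s)-\theta(t)|\quad\text{for a.e. }s\in(-\delta_0,\delta_0),\tag{8}$$
$$|L_t(w)-L_0(w)|\le K(|w|+|t|)\,|\theta(t)|\quad\text{for }w\in D_{\delta_0}^+.\tag{9}$$
*If $\varphi(t)$ is interior to a side, then $\operatorname{Re}L_t=\frac12\log(Q\circ\varphi)$ on a real neighbourhood of $t$.*

*Proof.* Since $U\circ\varphi$ is $C^1$ and vanishes on the real axis, we have, componentwise,
$$X_t(s)=\int_t^s v_{\varphi(t),\varphi(s)}(\varphi(\tau))\,b(\tau)\,d\tau.\tag{10}$$
By monotonicity of $\theta$, the arc from $\varphi(t)$ to $\varphi(s)$ stays within $C|s-t||\theta(s)-\theta(t)|$ of the tangent at $\varphi(t)$. Hence
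$$|X_t(s)|\le C|s-t|^2|\theta(s)-\theta(t)|.$$
As $\langle b(s),b(s)\rangle$ is positive, this gives (8). With (7), it also gives the last assertion.

For (9), let $a=\varphi(t)$ and $Z=\varphi(w)$. Then
$$X_t(w)-X_0(w)=2i\int_a^Z(\omega_{a,Z}-\omega_{0,Z})-2i\int_0^a\omega_{0,Z}.$$
On $\overline\Omega$ we have $|S_a-S_0|\le C|\theta(t)|$, so the coefficients of $\omega_{a,Z}-\omega_{0,Z}$ are $O(|\theta(t)|)$. Integrating along the segment $[a,Z]$ bounds the first term by $C(|w|+|t|)|\theta(t)|$. Integrating along the boundary, as above, bounds the second by $Ct^2|\theta(t)|$. ∎

## 4. There are finitely many sides

**Lemma 6.** *Let $\theta$ be continuous and nondecreasing on $(-\delta_0,\delta_0)$, with $\theta(0)=0$. Let $T\subset(0,\delta_0)$ accumulate at $0$. For $t\in T\cup\{0\}$, let $L_t$ be bounded and holomorphic on $D_{\delta_0}^+$ and satisfy (8) and (9). Suppose that, for each $t\in T$, the function $\theta$ is constant near $t$ and the restriction of $\operatorname{Re}L_t$ to the real axis has a local minimum at $t$. Then $\theta=0$ near $0$.*

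*Proof.* For $t\in T$, (8) shows that $M_t=L_t+i\theta(t)$ has real boundary values near $t$. It therefore extends holomorphically across $t$, and the hypothesis gives
$$M_t'(t)=0,\qquad M_t''(t)\ge0.$$

Fix $\delta<\delta_0$ with $K\delta\le\frac14$. For $n\ge1$, choose $t_1,\dots,t_n\in T$ with $t_1\le\delta/4$ and $t_{j+1}\le t_j/4$. Put
$$R(w)=\prod_{j=1}^n(w-t_j)^{-2},\qquad \gamma_j=\prod_{i\ne j}(t_j-t_i)^{-2},\qquad I=\int_{-\delta}^\delta R\,d\theta .$$
The integral $I$ is finite, because $\theta$ is constant near each pole. Below, $C_n$ denotes constants that depend on $n$ and $K$ but not on the points $t_j$.

**Step 1: an identity.** Let $D_j$ and $D_j'$ be the discs with centre $t_j$ and radii $t_j/2$ and $t_j/4$. The $D_j$ are disjoint. Choose smooth cutoffs $0\le\chi_j\le1$, supported in $D_j$ and equal to $1$ on $D_j'$, with $|\nabla\chi_j|\le C/t_j$. Define
$$L=L_0+\sum_j\chi_j(L_{t_j}-L_0),\qquad e(s)=\operatorname{Im}L(s)+\theta(s).$$
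The function $e$ vanishes near each $t_j$.

Apply Stokes' formula to $LR'\,dw$ on $D_\delta^+$ with half-discs of small radius $\varepsilon$ around the $t_j$ removed, and take imaginary parts. Boundedness of $L$ justifies passing to the real axis.

On the real intervals, write $\operatorname{Im}L=e-\theta$ and integrate $-\theta R'$ by parts. Their contribution is
$$I-[\theta R]_{-\delta}^{\delta}+\int_{-\delta}^\delta eR'\,ds+\sum_j\theta(t_j)\,[R]_{t_j-\varepsilon}^{t_j+\varepsilon}.$$

On the clockwise semicircle around $t_j$, we have $L=M_{t_j}-i\theta(t_j)$. The constant part cancels the $j$-th term of the last sum. Since $M_{t_j}R'$ is real on the real axis, the other part contributes
$$-\pi\operatorname{Res}_{t_j}(M_{t_j}R')=\pi\operatorname{Res}_{t_j}(M_{t_j}'R)=\pi\gamma_jM_{t_j}''(t_j)\ge0.$$

On $|w|=\delta$, we have $L=L_0$ and $|w-t_j|\ge3\delta/4$. Dropping the nonnegative residue terms, we obtain
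$$I\le C_0\,n\Big(\frac{3\delta}4\Big)^{-2n}+\int_{-\delta}^\delta|e|\,|R'|\,ds+2\iint_{D_\delta^+}|\partial_{\bar w}L|\,|R'|,\tag{11}$$
where $C_0$ is independent of $n$ and of the $t_j$.

**Step 2: the error away from the poles.** On $[-\delta,0]\cup[2t_1,\delta]$, (8) gives $|e|\le\frac14|\theta|$. The function $R$ increases on $[-\delta,0]$, decreases on $[2t_1,\delta]$, and is at least $R(2t_1)$ on $[0,2t_1]$. By Fubini's theorem,
$$\int_{-\delta}^0|\theta||R'|\,ds\le\int_{-\delta}^0R\,d\theta,$$
$$\int_{2t_1}^\delta\theta|R'|\,ds\le\int_0^\delta R(\max\{s,2t_1\})\,d\theta(s)\le\int_0^\delta R\,d\theta .$$
These two intervals thus contribute at most $I/4$ to (11).

**Step 3: the error near the poles.** Let $P(r)=\prod_j(r+t_j)^{-2}$. On $[0,\infty)$ it is decreasing and at most $R$. Outside $\bigcup D_j'$ we have $|w|+t_j\le9|w-t_j|$ for every $j$, so
$$|R'(w)|\le C_n|P'(|w|)|\qquad\Big(w\notin\bigcup D_j'\Big).\tag{12}$$
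On $[0,2t_1]$, applying (8) with $t=0$ and $t=t_j$ gives
$$|e(s)|\le2Kt_1\,\theta(s)\,\mathbf 1_{\{s\notin\bigcup D_j'\}}+Kt_1\sum_j|\theta(s)-\theta(t_j)|\,\mathbf 1_{D_j}(s).$$
By (12) and Fubini's theorem, the first term contributes at most $C_nt_1\int_0^\delta P\,d\theta\le C_nt_1I$.

For real $s\in D_j$ and $i\ne j$, the ratio $|s-t_i|/|t_j-t_i|$ lies in $[\frac13,\frac53]$, and $|s-t_i|\ge\frac12|s-t_j|$. Hence
$$|R'(s)|\le C_n\gamma_j|s-t_j|^{-3},\qquad \gamma_j(s-t_j)^{-2}\le C_nR(s).$$
Fubini's theorem also gives
$$\int_{D_j\cap\mathbb R}\frac{|\theta(s)-\theta(t_j)|}{|s-t_j|^3}\,ds\le\frac12\int_{D_j\cap\mathbb R}\frac{d\theta(s)}{(s-t_j)^2}.$$
So the second term contributes at most $C_nt_1I$ as well.

**Step 4: the area integral.** The function $\partial_{\bar w}L$ vanishes outside the annuli $D_j\setminus D_j'$. On the $j$-th annulus, (9) gives $|\partial_{\bar w}L|\le CK\theta(t_j)$, and (12) gives $|R'|\le C_nP(t_j)/t_j$. The integral over this annulus is therefore at most
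$$C_nt_j\,\theta(t_j)P(t_j)\le C_nt_j\int_0^{t_j}P\,d\theta\le C_nt_1I.$$

**Step 5: conclusion.** We have shown that
$$I\le C_0n(3\delta/4)^{-2n}+\big(\tfrac14+C_nt_1\big)I .$$
Since $T$ accumulates at $0$, for each $n$ we can choose the points so that $C_nt_1\le\frac14$. Then $I\le2C_0n(3\delta/4)^{-2n}$. On the other hand, $R\ge(\delta/2)^{-2n}$ on $[-\delta/4,\delta/4]$. Therefore
$$\theta(\delta/4)-\theta(-\delta/4)\le2C_0\,n\,(2/3)^{2n}.$$
Neither $\delta$ nor $C_0$ depends on $n$. Let $n\to\infty$. ∎

**Proof of Theorem 1, part 1.** Suppose that there are infinitely many sides. Their lengths are summable, so a sequence of distinct sides converges to a point $p$. This point is not interior to a side, so $p\in E$.

Use the coordinates of §3 at $p$. By Proposition 4(d), each side of the sequence contains an interior local minimum $\varphi(t)$ of $Q$. After reflecting $\Omega$ if necessary, infinitely many of these parameters $t$ are positive. Lemmas 5 and 6 show that $\theta=0$ near $0$. Then $p$ is interior to a side, a contradiction.

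Distinct sides are disjoint because $\partial\Omega$ is $C^1$. ∎

## 5. Analytic arcs and their endpoints

We now prove parts 2 and 3 of Theorem 1. By part 1, $E$ is either $\partial\Omega$ or a finite union of nondegenerate closed arcs. Use the coordinates of §3 at $p\in E$. After a reflection, one of the following holds for small $\varepsilon$:

* **Interior case:** $J=[-\varepsilon,\varepsilon]$ satisfies $\varphi(J)\subset E$.
* **Endpoint case:** $J=[0,\varepsilon]$ satisfies $\varphi(J)\subset E$, and $\varphi([-\varepsilon,0])$ lies on a side.

### A Volterra system

Put $W=\mathcal W_0\circ\varphi$, which is bounded and holomorphic on $D_\varepsilon^+$. With $\lambda$ the eigenvalue of $u_i$, let
$$\kappa_i(z,z^*,Z)=\tfrac\lambda4(z^*-z)\,\beta\big(\tfrac\lambda4(z-Z)(z^*-Z)\big),$$
so that $v_{0,Z}(z)=\kappa_i(z,\bar z,Z)$. Consider the following system for a $\mathbb C^N$-valued function $X$ and a scalar function $S$:
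$$\begin{aligned}X^i(w)&=\int_0^w\kappa_i\big(\varphi(\tau),S(\tau),\varphi(w)\big)\,(W^i-X^i)(\tau)\,\varphi'(\tau)\,d\tau,\\ S(w)&=\int_0^w\langle W-X,W-X\rangle(\tau)\,\varphi'(\tau)\,d\tau.\end{aligned}\tag{13}$$

We work with functions continuous on $\overline{D_\varepsilon^+}$ and holomorphic inside. On the unit ball for the supremum norm, the right side of (13) has size $O(\varepsilon)$ and Lipschitz constant $O(\varepsilon)$. For small $\varepsilon$, there is thus a unique solution $(X,S)$ in this ball.

The same contraction argument gives uniqueness in the unit ball of continuous functions on $J$. The restriction of $(X,S)$ solves (13) on $J$, by dominated convergence.

The pair $(X_0,\overline\varphi)$ also solves (13) on $J$. Indeed, $(W-X_0)\varphi'=b$, so the first equation is (10). By (7) and Proposition 4(c), the second integrand is $\langle b,b\rangle/\varphi'=\overline{\varphi'}$ almost everywhere on $J$. We conclude that
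$$S=\overline\varphi\quad\text{on }J.\tag{14}$$

In the interior case, $w\mapsto\overline{S(\bar w)}$ continues $\varphi$ holomorphically across $0$. Since $|\varphi'|$ is bounded below, $\partial\Omega$ is analytic at $p$. This proves part 2.

### The endpoint case

On $[-\varepsilon,0]$, the functions $\varphi$, $\varphi'$ and $W=b/\varphi'$ are real. The Picard iterates for (13) starting from $0$ are therefore real there, and so is $S$.

Set $\Phi(\zeta)=\varphi(\zeta^2)$ and $\Psi(\zeta)=S(\zeta^2)$ in the first quadrant near $0$. Both are real on the imaginary axis, so they extend by reflection to an upper half-disc. By (14) and the reflection formula, $\Psi=\overline\Phi$ on its whole diameter. Hence both extend holomorphically to a full disc.

We have $\Phi(-\bar\zeta)=\overline{\Phi(\zeta)}$. Since $|\varphi'|$ is bounded above and below, $\Phi(\zeta)=a\zeta^2+\cdots$ with $a>0$. For real $\zeta$, the function $x=\operatorname{Re}\Phi$ is even and $y=\operatorname{Im}\Phi$ is odd. Also $y\not\equiv0$, because $\varphi(J)\subset E$. Solving for $\zeta^2$ as an analytic function of $x$ gives
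$$y=x^mh(x),\qquad m\in\{\tfrac32,\tfrac52,\tfrac72,\dots\},\qquad c:=h(0)>0,$$
with $h$ analytic.

It remains to restrict $m$. Put $z=\Phi(\zeta)$. Then $\sqrt z$ is a holomorphic coordinate near $\zeta=0$, so $S$ is a convergent power series in $\sqrt z$. On the curved arc, $S-z=-2iy$. It follows that
$$S=z-2ic\,z^m+O(|z|^{m+1/2}).$$
The first equation of (13) now gives $X=O(|z|^{m+1})$, and the second gives $\langle W-X,W-X\rangle=dS/dz$. Thus, in $\Omega$ near $0$, with $0<\arg z<\pi$,
$$\langle\mathcal W_0,\mathcal W_0\rangle=1-2icm\,z^{m-1}+O(|z|^{m-1/2}).\tag{15}$$

On the side, $\mathcal X_0=0$, so $\langle\mathcal W_0,\mathcal W_0\rangle=Q$. At distance $s$ from the endpoint we obtain
$$Q(s)-1=2cm\sin\big(\pi(m-1)\big)s^{m-1}+O(s^{m-1/2}).$$
The inequality $\mu\ge0$ of Proposition 4(d) forces $\sin(\pi(m-1))=1$. Hence $m\in\{\frac32,\frac72,\frac{11}2,\dots\}$, which proves part 3.

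Each of these local graphs is $C^{1,1/2}$, and $\partial\Omega$ is compact. Theorem 1 follows. ∎

## 6. Proof of Theorem 2

The idea of counting the nodal domains of a directional derivative comes from [HO]. We use a standard consequence of the Jordan curve theorem:

> $(*)$ Suppose that $2n$ disjoint arcs in $\Omega$ end on $\partial\Omega$, possibly at common points, and that a continuous function is alternately positive and negative on them in cyclic order. Then the function has at least $n+1$ nodal domains.

By Lemma 3, we may take $Q=A^2$, where $A=-\partial_\nu u$ and $u$ is a second eigenfunction. By Theorem 1, $u\in C^1(\overline\Omega)$, and so $|A|=1$ on all of $E$. The zeros of $A$ are therefore interior to sides. By odd reflection, exactly $d$ nodal arcs enter $\Omega$ at a zero of order $d$.

Alessandrini [Al] proved that, in a bounded convex planar domain, the closure of the nodal set of any second eigenfunction meets the boundary at exactly two points. So $A$ has exactly two zeros $p_1,p_2$, and the sum of their orders is even. Since $u$ has two nodal domains, $(*)$ shows that both zeros are simple.

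Let $\Gamma$ be the side containing $p_1$. Take it horizontal, with $\Omega$ above it, and choose the sign of $u$ so that $A=1$ at its right endpoint. Suppose that $m\ge\frac72$ at both endpoints of $\Gamma$. We study $g=u_x$.

**Signs near an endpoint.** Put the origin at the right endpoint, and let $u^0=\sin(\sqrt{\lambda_2}\,y)/\sqrt{\lambda_2}$. The construction of $\mathcal W_0$ is linear in the solution. Applied to $u^0$, it gives an entire function equal to $1$ on the real axis, hence everywhere. With $\mathcal M(r)=\sup_{\Omega\cap B_r}|\nabla(u-u^0)|$, we get
$$2i\,\partial_z(u-u^0)=\mathcal W_0-1+O\big(|z|^2\mathcal M(|z|)\big).$$
By (15), $\mathcal W_0=1-icm\,z^{m-1}+O(|z|^{m-1/2})$. So $\mathcal M(r)=O(r^{m-1})$, and taking imaginary parts gives
$$g=-cm\operatorname{Re}(z^{m-1})+O(|z|^{m-1/2}).$$
Since $m-1\ge\frac52$, there are three short rays from this endpoint into $\Omega$ on which $g$ has signs $-,+,-$. By symmetry, the signs at the left endpoint are $-,+,-$ if $A=-1$ there, and $+,-,+$ if $A=1$. Just above a zero of $A$ in $\Gamma$, the sign of $g$ is that of $A'$.

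**Counting.** Let $\Gamma'$ be the point or side where the upper horizontal support line touches $\partial\Omega$. On the boundary, $g=-A\nu_x$ vanishes exactly on $\Gamma\cup\Gamma'\cup\{p_2\}$. Call the components of the rest of the boundary *active arcs*. Each active arc touches exactly one nodal domain of $g$.

* If $p_2\in\Gamma$, we have found eight alternating signs along $\Gamma$. There are at least five nodal domains, and two active arcs.
* If $p_2\in\Gamma'$, we have found the signs $-,+,-,+,-,+,-$ along $\Gamma$. There are at least four nodal domains, and two active arcs.
* Otherwise we have the same seven signs, and $g>0$ on the active arc between $p_2$ and $\Gamma'$. There are at least five nodal domains, and three active arcs.

In every case, two nodal domains of $g$ touch no active arc. Since $g\in H^1(\Omega)\cap C(\overline\Omega)$ and $-\Delta g=\lambda_2g$, the restrictions of $g$ to these domains, extended by zero, lie in $H_0^1(\Omega)$ and have Rayleigh quotient $\lambda_2$. Some nonzero combination of them is orthogonal to the first eigenfunction, and is therefore a second eigenfunction. It vanishes on an open set, which contradicts analyticity.

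Hence $m=\frac32$ at an endpoint of $\Gamma$. ∎
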